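# Small Sub-Riemannian Balls and Attainable Sets Are Euclidean in Corank One

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the set of endpoints that a control-affine system on an $n$-dimensional Riemannian manifold can reach with a prescribed cost. Suppose that there are $n-1$ independent, bracket generating inputs and that the running cost is strongly convex in the control. We prove that this set is a topological ball for short times and bounded rescaled costs, with no assumption on abnormal extremals. Without drift, the value function becomes a sum of squares in suitable continuous coordinates. In particular, the small balls and spheres of every sub-Riemannian manifold of corank one are homeomorphic to Euclidean ones. This answers a question of Montgomery affirmatively for all three-dimensional manifolds. In higher corank we reach the same conclusion under a second order condition on the abnormal minimizers of the nilpotent approximation, which covers rolling surfaces. Finally, a construction on $\mathbb R^4$ shows that the corank restriction is sharp: the answer is affirmative for all smooth structures of rank $m\ge2$ in dimension $n$ if and only if $n-m\le1$.

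**MSC (2020)** 49K15, 53C17, 93B03, 58E25

## 1 Introduction

Let $M$ be an $n$-dimensional Riemannian manifold, $y_0\in M$ and $T\in(0,1]$. We consider the control system
$$
\dot y(t)=f_0(t,y(t))+\sum_{i=1}^m u_i(t)f_i(y(t)),\qquad y(0)=y_0, \tag{1.1}
$$
with the cost
$$
J(u(\cdot))=\int_0^T f^0(t,y(t),u(t))\,dt. \tag{1.2}
$$
A control $u(\cdot)\in L^2(0,T;\mathbb R^m)$ is admissible if its trajectory exists on $[0,T]$. As in Cui, Deng and Zhang [10], there are two associated problems.

**Problem I.** *Minimize $J$ over all admissible controls.*

**Problem II.** *Given $y_1\in M$, minimize $J$ over the admissible controls with $y(T)=y_1$.*

Denote their optimal values by $V_*$ and $V(y_1)$, and put
$$
\mathcal R(T,c)=\{y_1\in M;\ V(y_1)\le c\}.
$$

The second order conditions of [5, 10] describe these problems near one optimal pair. In Riemannian geometry, which is the model example of [10], one also knows how the solutions for different endpoints fit together: below the injectivity radius, the exponential map turns the distance into the Euclidean norm. We ask how much of this picture survives when $m<n$.

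The basic case is $f_0=0$ and $f^0=|u|^2$, with a bracket generating distribution $\Delta=\operatorname{span}\{f_1,\dots,f_m\}$. Then $V=d(y_0,\cdot)^2/T$, where $d$ is the sub-Riemannian distance, and $\mathcal R(T,c)$ is a closed metric ball. The number $n-m$ is called the corank. When it is positive, there is no positive injectivity radius, and abnormal minimizers can make $d$ non-Lipschitz at points of every small sphere. Montgomery [13, Section 10.3] posed the problem of whether small balls are nevertheless homeomorphic to Euclidean balls. Agrachev [1] pointed out that it was not even known whether they are contractible, or whether small spheres are topological manifolds.

Baryshnikov [6] answered the question for distributions of step two. Rizzi and Rovelli [16] recently did so under an index condition on the minimizers of the metric tangent space, and showed that small spheres are then Lipschitz hypersurfaces. Homogeneous structures, such as the flat Martinet structure studied in [3], are handled by their dilations. To our knowledge, the general three-dimensional case has remained open.

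The purpose of this paper is to settle the problem in corank one and to determine how far the result extends.

- In corank one the answer is affirmative without further hypotheses, with a radius that is locally uniform in the center. The result holds for Problem II with a drift and a general strongly convex cost (Theorem 3.1 and Corollary 3.1).
- In any corank, it is affirmative if each abnormal minimizer of the nilpotent approximation is unique, has corank one, and satisfies the second order sufficient condition (Theorem 3.2).
- For every $m\ge2$ and $n\ge m+2$, some additional hypothesis is necessary (Theorem 3.3).

The main idea is to release one terminal coordinate. The resulting problem lies between Problems I and II. In suitable variables its constraint is linear, and its second variation is positive at *every* small control, extremal or not. The controls of cost at most $c$ with $n-1$ prescribed terminal coordinates therefore form a convex set, on which the last coordinate sweeps out an interval. No description of the abnormal extremals is needed. This use of strong convexity is related to Polyak's convexity principle [14]. That principle requires a surjective differential, which our endpoint mapping need not have.

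The construction for Theorem 3.3 borrows three devices. Integrals of squares are used to confine nearly shortest curves, as in [12, 9]. The distribution is polynomial in one variable with flat coefficients, like the one built for the Sard problem in [11]. Lengths are estimated by the calibration associated with geodesics in jet spaces [8].

Section 2 collects preliminaries. Section 3 states the results, and Section 4 illustrates them by two examples. Section 5 contains the estimates of trajectories, and Section 6 completes the proofs.

## 2 Some preliminaries

### 2.1 The endpoint mapping

For the following standard facts see [2, 5, 15]. The endpoint mapping $E:u(\cdot)\mapsto y(T)$ is smooth on the open set of admissible controls. Weak convergence of controls implies uniform convergence of trajectories, provided that these stay in a compact set. If $f_0=0$ and $\Delta$ is bracket generating, then $E$ is an open mapping.

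The *corank* of a control $u$ is the codimension of $\operatorname{Im}D_uE$. The control is *regular* if its corank is zero, and *abnormal* otherwise. Covectors annihilating $\operatorname{Im}D_uE$ correspond to solutions $\psi(\cdot)$ of the homogeneous dual equation that annihilate $\Delta$ along the trajectory. For such a solution and any smooth vector field $X$,
$$
\frac d{dt}\langle\psi,X\rangle=\Big\langle\psi,\Big[f_0+\sum_i u_if_i,X\Big]\Big\rangle. \tag{2.1}
$$

In the sub-Riemannian case, $f_1,\dots,f_m$ is a local orthonormal frame of $\Delta$. A *minimizer* is a control on $[0,1]$ of least $L^2$ norm among those with the same endpoint. A *normal multiplier* of $u$ is a covector $\psi_1$ with $\psi_1\circ D_uE=\langle u,\cdot\rangle_{L^2}$. A regular minimizer has exactly one.

### 2.2 Nilpotent approximation and topological submersions

Fix privileged coordinates at $y_0$, with dilations $\delta_\epsilon$ (see [7] or [2, Chapter 10]). The fields $f_i^\epsilon=\epsilon(\delta_{1/\epsilon})_*f_i$ extend smoothly across $\epsilon=0$. Their values $\hat f_i$ at $\epsilon=0$ form the *nilpotent approximation*. The functions
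$$
d_\epsilon(q)=|\epsilon|^{-1}d(y_0,\delta_\epsilon q)
$$
converge locally uniformly to its distance $d_0$ from the origin. Thus $d_\epsilon(q)$ is jointly continuous in $(\epsilon,q)$. For small $|\epsilon|$, the $f^\epsilon$-trajectories of length at most $2$ from the origin stay in a fixed compact set.

Let $E_\epsilon$ be the corresponding endpoint mapping, and let $\Xi$ be the generator of the dilations. Homogeneity gives
$$
D_uE_0(u)=\Xi(E_0(u)). \tag{2.2}
$$
The sphere $\{d_0=1\}$ meets each nontrivial orbit of the positive dilations once, so it is homeomorphic to $S^{n-1}$.

A map between topological manifolds is a *topological submersion* if it is a coordinate projection in suitable continuous charts near each point. We use Siebenmann's theorem [17, Section 6]: *a proper topological submersion between topological manifolds is a locally trivial fiber bundle.*

### 2.3 Two lemmas

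**Lemma 2.1.** *Let $\mathcal K$ be a convex subset of a Hilbert space. Let $I:\mathcal K\to\mathbb R$ be strictly convex with minimum at $p_0$, and let $\zeta:\mathcal K\to\mathbb R$ be continuous. Consider*
$$
v(z)=\inf\{I(p);\ p\in\mathcal K,\ \zeta(p)=z\}
$$
*on the set of $z$ where the infimum is attained. Then $v$ is strictly decreasing for $z\le\zeta(p_0)$ and strictly increasing for $z\ge\zeta(p_0)$.*

**Proof.** Let $p$ realize $v(z)$, and let $z'\ne z$ lie in the closed interval with ends $\zeta(p_0)$ and $z$. Some point $p'\neq p$ of the segment $[p_0,p]$ satisfies $\zeta(p')=z'$. Since $I(p_0)<I(p)$, convexity gives $v(z')\le I(p')<v(z)$. $\Box$

**Lemma 2.2.** *Let $\mathcal B\subset\mathbb R^n$ be compact and $O\subset\mathbb R^n$ open. Suppose that $\mathcal B\cap\overline O=U_+\cup U_-$, where $U_\pm$ are compact and $U_+\cap U_-\subset O$. Let $\gamma_\pm$ be paths in $\mathcal B$ with a common initial point outside $\overline O$ and a common final point in $O$. Assume that every point of $\gamma_\pm$ in $\overline O$ belongs to $U_\pm$. Then some continuous map $\mathcal B\to\mathbb R/\mathbb Z$ has degree one on the loop $\gamma_+\gamma_-^{-1}$.*

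**Proof.** The compact sets $U_\pm\cap\partial O$ are disjoint and cover $\mathcal B\cap\partial O$. Choose a continuous real function $\varphi$ equal to $0$ on $U_+\cap\partial O$ and to $1$ on $U_-\cap\partial O$. The map equal to $\varphi$ mod $\mathbb Z$ in $\overline O$, and to $0$ elsewhere, is continuous on $\mathcal B$.

Along $\gamma_+$ it lifts to the function equal to $\varphi$ in $\overline O$ and $0$ elsewhere. Along $\gamma_-$ it lifts to the function equal to $\varphi-1$ in $\overline O$ and $0$ elsewhere. Both lifts start at $0$, and their final values differ by one. $\Box$

## 3 Statement of the main results

We use the following assumptions.

**(C1)** The fields $f_0,\dots,f_m$ are smooth. The fields $f_1,\dots,f_m$ are pointwise linearly independent and bracket generating.

**(C2)** The function $f^0$ is smooth, and there is $\Lambda>0$ such that, everywhere,
$$
f^0\ge\Lambda^{-1}|u|^2-\Lambda,\qquad \nabla_u^2f^0\ge\Lambda^{-1}\mathrm{Id},\qquad |\nabla_y^j\nabla_u^kf^0|\le\Lambda(1+|u|)^{2-k}\quad(j+k\le2).
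$$

### 3.1 Systems of corank one

**Theorem 3.1.** *Assume (C1), (C2) and $m=n-1$. There is $\epsilon_0>0$, locally uniform in $y_0$, such that the following hold whenever $0<T\le\epsilon_0$ and $V_*<c\le\epsilon_0/T$.*

**(i)** *The set $\mathcal R(T,c)$ is homeomorphic to a closed $n$-ball. More precisely, in smooth coordinates $(x,z)\in\mathbb R^{n-1}\times\mathbb R$,*
$$
\mathcal R(T,c)=\{(x,z);\ x\in D,\ z_-(x)\le z\le z_+(x)\}. \tag{3.1}
$$
*Here $D$ is a compact convex set with nonempty interior. The functions $z_\pm$ are continuous on $D$, locally Lipschitz in its interior, and coincide exactly on $\partial D$.*

**(ii)** *Suppose also that $V$ is upper semicontinuous at the points of $\mathcal R(T,c)$, which is automatic if $f_0=0$. Then there is a homeomorphism $H$ of $\mathcal R(T,c)$ onto the closed Euclidean ball of radius $\sqrt{c-V_*}$ such that*
$$
V=V_*+|H|^2 .
$$

With a drift, the value function can be discontinuous [4], so the hypothesis in (ii) is a real one.

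**Corollary 3.1.** *Let $M$ be a smooth sub-Riemannian manifold of corank one. Every $y_0\in M$ has a radius $r_0>0$, locally uniform in $y_0$, and a homeomorphism $H$ of $\overline B(y_0,r_0)$ onto the closed Euclidean ball of radius $r_0$ such that*
$$
d(y_0,y)=|H(y)|. \tag{3.2}
$$
*Hence the open balls, closed balls and spheres of radius at most $r_0$ centered at $y_0$ are homeomorphic to their Euclidean counterparts.*

This is Theorem 3.1(ii) with $f_0=0$, $f^0=|u|^2$ and a local orthonormal frame, after rescaling $H$. In corank zero, (3.2) is given by normal coordinates. Thus the conclusion holds on every three-dimensional sub-Riemannian manifold.

### 3.2 Systems of higher corank

Here we consider only the sub-Riemannian case.

**(C3)** Every nonzero abnormal minimizer $u$ of the nilpotent approximation at $y_0$, starting from the origin, is the only minimizer with its endpoint and has corank one. It has a normal multiplier $\psi_1$ such that, for some $\gamma_1>0$,
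$$
\|v\|_{L^2}^2-\psi_1\big(D_u^2E_0(v,v)\big)\ge\gamma_1\|v\|_{L^2}^2,\qquad v\in\ker D_uE_0 . \tag{3.3}
$$

Inequality (3.3) is the coercivity condition of [10, Theorem 3.4], where the form is expressed intrinsically using the curvature tensor.

**Theorem 3.2.** *Under (C3), there are $r_0>0$ and a homeomorphism $H$ of $\overline B(y_0,r_0)$ onto a closed Euclidean ball satisfying (3.2).*

**Theorem 3.3.** *Let $m\ge2$ and $n\ge m+2$. There are a smooth sub-Riemannian structure of rank $m$ on $\mathbb R^n$ and radii $r_k\to0$ such that both $B(0,r_k)$ and $\overline B(0,r_k)$ have nonzero first homology.*

**Corollary 3.2.** *Let $2\le m\le n$. All sufficiently small balls at every point of every smooth sub-Riemannian manifold of rank $m$ and dimension $n$ are homeomorphic to Euclidean balls if and only if $n-m\le1$.*

**Remark 3.1.** Corollary 3.2 concerns the class of all $C^\infty$ structures. The examples of Theorem 3.3 are neither analytic nor equiregular.

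## 4 Two illustrative examples

The first example shows that Corollary 3.1 lies beyond any method that produces Lipschitz spheres.

**Example 4.1.** On $\mathbb R^3$ take
$$
f_1=\partial_{x_1},\qquad f_2=\partial_{x_2}+x_1^4\big(x_1^2-\chi(x_2)\big)^2\partial_{x_3},
$$
where $\chi$ is any smooth function, for instance $e^{-1/x_2^2}\sin(1/x_2)$. The bracket $(\operatorname{ad}f_1)^8f_2$ is a nonzero constant multiple of $\partial_{x_3}$, so Corollary 3.1 applies.

Along a curve from $0$ of length at most $r$ that ends in $\{x_2\ge r-\rho\}$, one has $|x_1|=O(\sqrt\rho)$, and hence $|x_3|=O(\rho^2)$. Thus $\overline B(0,r)$ has Lebesgue density zero at $(0,r,0)$. No small sphere centered at $0$ is a Lipschitz hypersurface.

**Example 4.2.** *Condition (C3) holds whenever $m=2$ and the brackets of length at most three span $T_{y_0}M$.*

Let $u\neq0$ be an abnormal minimizer of the nilpotent approximation, with abnormal covector $\psi(\cdot)\ne0$. Since $|u|$ is constant, differentiating $\langle\psi,\hat f_i\rangle=0$ by (2.1) gives $\langle\psi,[\hat f_1,\hat f_2]\rangle=0$. A second differentiation gives
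$$
u_1a_1+u_2a_2=0,\qquad a_i=\langle\psi,[\hat f_i,[\hat f_1,\hat f_2]]\rangle .
$$
The vector $(a_1,a_2)$ is constant, because brackets of length four vanish. It determines $\psi(0)$ and is therefore nonzero. Hence $u$ takes values in a line, and minimality forces $u$ to be constant. The same relation now determines $\psi(0)$ up to a factor, so $u$ has corank one.

The coordinates of weight one may be chosen so that $\dot y_i=u_i$. By the Cauchy–Schwarz inequality, a constant control is the unique minimizer with its endpoint. It has the normal multiplier $\psi_1=\sum u_i\,dy_i$. Since $\psi_1\circ E_0$ is linear, (3.3) holds with $\gamma_1=1$.

In particular, Theorem 3.2 applies to every metric on a distribution with growth vector $(2,3,5)$. This includes two surfaces rolling without slipping or twisting, when their Gaussian curvatures differ at the contact points [5, Chapter 24].

## 5 Estimates of trajectories

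### 5.1 Second variation with one free terminal coordinate

Assume (C1), (C2) and $m=n-1$. Choose coordinates $y=(x,z)$ centered at $y_0$, with $\partial_z$ transverse to $\Delta$. Rescale time to $[0,1]$ and put $v(t)=Tu(Tt)$.

The velocity $p=\dot x$ is an invertible affine function of $v$, of the form $p=\mathcal A(y)v+Tf_0^x(Tt,y)$, where $f_0^x$ is the $x$-component of $f_0$. Taking $p$ as the control, we obtain
$$
\dot x=p,\qquad \dot z=\omega(y)\cdot p+T\omega_0(Tt,y),\qquad I(p):=TJ=\int_0^1\mathcal L(t,y,p)\,dt, \tag{5.1}
$$
with $\omega,\omega_0$ smooth and $\mathcal L=T^2f^0(Tt,y,v/T)$. The endpoint is $(\pi p,\zeta(p))$, where
$$
\pi p=\int_0^1p\,dt,\qquad \zeta(p)=z(1).
$$
Note that $\pi$ is linear. Below, $\|\cdot\|$ is the norm of $L^2(0,1;\mathbb R^m)$.

**Proposition 5.1.** *There are $\delta,c_1>0$, locally uniform in $y_0$, with the following property. For $T\le\delta$, the functions $I$ and $\zeta$ are defined and Lipschitz on $\{\|p\|\le\delta\}$, and*
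$$
\frac{d^2}{d\tau^2}I(p+\tau k)\ge c_1\|k\|^2
$$
*along every segment in this ball.*

**Proof.** For small $\delta$, all trajectories stay in a fixed compact part of the chart. By (C2) and the chain rule, there are constants $c_1,C>0$, independent of $T$, such that
$$
2c_1\mathrm{Id}\le\mathcal L_{pp}\le C\,\mathrm{Id},\qquad |\mathcal L_p|+|\mathcal L_{py}|\le C(T+|p|),\qquad |\mathcal L_y|+|\mathcal L_{yy}|\le C(T+|p|)^2 .
$$
Let $X_1$ and $X_2$ be the first and second $\tau$-derivatives of the trajectory of $p+\tau k$. Since (5.1) is affine in $p$, the variational equations and Gronwall's inequality give
$$
\|X_1\|_\infty\le C\|k\|,\qquad\|X_2\|_\infty\le C\|k\|^2 .
$$
These bounds imply the Lipschitz assertions and justify differentiating twice under the integral. We get
$$
\begin{aligned}
\frac{d^2I}{d\tau^2}&=\int_0^1\big\{\mathcal L_{pp}(k,k)+2\mathcal L_{py}(k,X_1)+\mathcal L_{yy}(X_1,X_1)+\mathcal L_y(X_2)\big\}\,dt\\
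&\ge(2c_1-C\delta-C\delta^2)\|k\|^2 .
\end{aligned}
$$
It remains to decrease $\delta$. $\Box$

### 5.2 Nearly straight trajectories in dimension four

We now construct a hole in a ball of radius close to $1$. The coordinate $x_3$ forces a nearly straight curve to choose one of two narrow channels. The coordinate $x_4$ keeps the two resulting families apart, until they meet in an isolated region and close a loop.

**Cutoff functions.** Fix smooth compactly supported functions $\varphi_1,\varphi_2,\beta_2,\beta_3:\mathbb R\to[0,1]$ and $\beta_1:\mathbb R\to[0,\infty)$ such that:

- $\operatorname{supp}\varphi_1\subset(\frac15,\frac25)$, and $\varphi_1=1$ on a closed interval $I_1\supset\operatorname{supp}\beta_1$;
- $\operatorname{supp}\varphi_2\subset(\frac35,2)$, and $\varphi_2=1$ on $\operatorname{supp}\beta_2$;
- $\beta_2$ is nondecreasing on $(-\infty,1]$ and equals $1$ on $[\frac34,\frac54]$;
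- $\operatorname{supp}\beta_3\subset(\frac34,1)$, and $\beta_3=1$ on $[\frac45,\frac9{10}]$;
- $\int_{\mathbb R}\beta_1=\int_0^1\beta_2$.

**Constants and polynomials.** Put $\mu_0=2\cdot10^5$, $C_0=91+22\mu_0^2$ and $K=500$. Fix $L\ge2\mu_0$ with $C_0L^{-2}\max\beta_1\le\frac1{100}$. Define
$$
q(\xi)=\frac{3\xi-\xi^3}2,\qquad
s(\xi)=\frac{2\xi}{1+\xi^2}\left[1-\frac{(\xi^2-1)^2}4\Big(\frac{K^2-\xi^2}{K^2+1}\Big)^j\right].
$$
The bracket vanishes at $\xi^2=-1$, so $s$ is an odd polynomial. Fix the integer $j$ so large that
$$
s(1)=1,\qquad 0\le s(\xi)\le\frac{2\xi}{1+\xi^2}\quad(0\le\xi\le K).
$$
On $[-K,K]$ put $g=\sqrt{1-s^2}$ and $G(\xi)=\int_0^\xi g$, and let $S=G(1)$. Then
$$
\frac{|1-\xi^2|}{1+\xi^2}\le g(\xi)\le1,\qquad 0<S\le1. \tag{5.2}
$$

**The system.** Let $\kappa=\deg s+12$ and $N=2\kappa+4$. For $h>0$, use the rescaled coordinates
$$
\xi=x_1/h,\qquad\eta=x_2/h,\qquad W=x_3/h^6,\qquad Z=x_4/h^{\kappa+1},
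$$
and set
$$
\begin{aligned}
P&=\varphi_1(x_2)^2\,\frac{\xi^2-L^2}L+\varphi_2(x_2)^2(\xi^2-1),\qquad \theta=1-h\beta_3(x_2)W^2,\\
A_h&=h^5P^2,\qquad B_h=h^\kappa\big[\beta_2(x_2)\,\theta\,s(\xi)-\beta_1(x_2)\,q(\xi/L)\big].
\end{aligned}
$$
The functions $A_h$ and $B_h$ are polynomials in $(x_1,x_3)$ of fixed degree, less than $N$ in $x_1$. Their coefficients are functions of $x_2$ supported in $(\frac15,2)$, and **they tend to zero in $C^\infty$ as $h\to0$**.

We allow additional smooth terms $A'(x_1,x_2)$, even in $x_1$, and $B'(x_1,x_2,x_3)$, odd in $x_1$, subject to
$$
|A'|+|B'|\le h^{\kappa+2}\quad\text{on }\{|x_1|\le1,\ |x_2|<2,\ |x_3|\le1\}. \tag{5.3}
$$
Consider the orthonormal frame
$$
f_1=\partial_{x_1},\qquad f_2=\partial_{x_2}+(x_1^N+A_h+A')\partial_{x_3}+(x_1^{N+1}+B_h+B')\partial_{x_4}. \tag{5.4}
$$
The length of a trajectory is the Euclidean length of its projection to the $(x_1,x_2)$-plane. The reflection $(x_1,x_4)\mapsto(-x_1,-x_4)$ preserves trajectories and their lengths.

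**Proposition 5.2.** *Let $r=1+h(S+\frac1{40})$, and let $\mathcal B$ be the compact set of endpoints of trajectories of (5.4) from $0$ of length at most $r$. For all sufficiently small $h$, uniformly in $A'$ and $B'$, there are two trajectories $\gamma_\pm$ from $0$ with the following properties. They have length less than $r$, are exchanged by the reflection, and have the same endpoint. Some continuous map $\mathcal B\to\mathbb R/\mathbb Z$ has degree one on $\gamma_+\gamma_-^{-1}$.*

**Proof.** Put $Y=1/h$ and
$$
O=\{\eta>Y-20,\ |W|<90\}.
$$
Parametrize curves by arc length $t\in[0,\ell]$ in the $(\xi,\eta)$-plane. A subscript $e$ denotes a terminal value. The symbol $o(1)$ refers to $h\to0$ and is uniform in all curves considered.

Call a trajectory from $0$ a *competitor* if $\ell\le Y+S+\frac1{40}$ and it ends in $\overline O$. A competitor satisfies
$$
\int_0^\ell(1-\dot\eta)\,dt\le22,\qquad\int_0^\ell\dot\xi^2dt\le44,\qquad|\xi|=O(h^{-1/2}). \tag{5.5}
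$$
Thus $|x_1|^N=O(h^{\kappa+2})$, and (5.3) gives
$$
W(t)=\int_0^tP^2\,d\eta+o(1). \tag{5.6}
$$
As soon as $W$ is known to be bounded, the same argument gives
$$
Z_e=\int\big[\beta_2\theta s(\xi)-\beta_1q(\xi/L)\big]\,d\eta+o(1). \tag{5.7}
$$

**Step 1.** We show that every competitor satisfies
$$
\max|P|\le\mu_0,\qquad\int_0^\ell P^2dt\le C_0. \tag{5.8}
$$
Let $\mu=\max|P|$ along the curve. By (5.5), (5.6) and $W_e\le90$,
$$
\int_0^\ell P^2dt\le91+22\mu^2. \tag{5.9}
$$
Locally $P=\varphi^2(\xi^2-\lambda^2)/\lambda$, where $(\varphi,\lambda)$ is $(\varphi_1,L)$ or $(\varphi_2,1)$. Hence $\varphi|\xi|/\lambda\le\sqrt{1+|P|}$. Since $h|\xi|=o(1)$, differentiation gives
$$
|\dot P|\le\sqrt{1+\mu}\,\big(2|\dot\xi|+o(1)\big).
$$
On a time interval of length $176$ containing a maximum point of $|P|$, the variation of $P$ is therefore at most $177\sqrt{1+\mu}$. If $\mu>\mu_0$, this is less than $\mu/2$. Then $\int P^2dt\ge44\mu^2$, contradicting (5.9). This proves (5.8).

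Consequently $W$ is bounded, $\theta=1-O(h)$, and $|\xi|\le K$ whenever $x_2\in\operatorname{supp}\beta_2$.

**Step 2.** We assign a sign to each competitor. In the strip $\{x_2\in I_1\}$, (5.8) gives $L/2\le|\xi|\le2L$. An excursion from this strip that later returns has zero increment of $\eta$, so its length is at most $22$ by (5.5). Thus $\xi$ has the same sign $\sigma\in\{1,-1\}$ at all visits to the strip.

For $\frac12\le a\le2$ we have $|q(a)-1|\le(a^2-1)^2$. Hence $|\sigma q(\xi/L)-1|\le P^2/L^2$ in the strip, and
$$
\Big|\sigma\int\beta_1q(\xi/L)\,d\eta-Y\int_{\mathbb R}\beta_1\Big|\le\frac1{100}.
$$
Define
$$
F=1-\beta_2+\sigma\beta_2\theta s(\xi),\qquad\mathcal D=\int_0^\ell(1-F\dot\eta)\,dt .
$$
We have $|F|\le1$, so the integrand of $\mathcal D$ is nonnegative. Also $\int\beta_2\,d\eta=Y\int_0^1\beta_2+\eta_e-Y$. Together with (5.7), this yields
$$
|\mathcal D-(\ell-Y-\sigma Z_e)|\le\tfrac1{100}+o(1). \tag{5.10}
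$$

**Step 3.** We bound $\mathcal D$ from below for a competitor with $\sigma=1$ and $\mathcal D\le3$.

The curve spends time at least $Y/10$ in $\{\frac45\le x_2\le\frac9{10}\}$. There $F=\theta s$ and $hW^2=1-\theta\le1-F\dot\eta$. Thus $W^2\le60$ on a subset of these times of measure at least $Y/20$. Moreover,
$$
\int_0^\ell(1-F)\,dt\le\mathcal D+\int_0^\ell(1-\dot\eta)\,dt\le25 .
$$
At some time $t_1$ in that subset we therefore have $s\ge F\ge1-500h$. It follows that
$$
|W(t_1)|\le8,\qquad\xi(t_1)=1+o(1). \tag{5.11}
$$

By (5.5), $\beta_2=1$ for all $t\ge t_1$. On this interval $1-F\dot\eta\ge\theta(1-s\dot\eta)$. Put
$$
\mathcal D'=\int_0^{t_1}(1-F\dot\eta)\,dt,
$$
$$
\mathcal D''=\int_{t_1}^\ell(1-s\dot\eta+g\dot\xi)\,dt=\frac12\int_{t_1}^\ell\big[(\dot\xi+g)^2+(\dot\eta-s)^2\big]dt .
$$
Both quantities are nonnegative. Since $g\dot\xi=\frac d{dt}G(\xi)$, we obtain
$$
\mathcal D\ge\mathcal D'+\mathcal D''+S-G(\xi_e)-o(1). \tag{5.12}
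$$
By reflection, a competitor with $\sigma=-1$ and $\mathcal D\le3$ satisfies
$$
\mathcal D\ge S+G(\xi_e)-o(1). \tag{5.13}
$$

**Step 4.** We prove that a common endpoint of two competitors of opposite signs lies in $O$.

Use subscripts $\pm$ for the two curves. Adding (5.10) for both gives
$$
\mathcal D_++\mathcal D_-\le\ell_++\ell_--2Y+\tfrac1{50}+o(1)\le2S+0.07+o(1)<3 .
$$
So (5.12) and (5.13) apply. After a reflection we may assume $\xi_e\ge0$. For the curve of positive sign we conclude that
$$
\mathcal D'+\mathcal D''\le0.08,\qquad\ell_+\ge Y-1. \tag{5.14}
$$
We now examine this curve before and after $t_1$.

We claim that $F\ge0$ on $[0,t_1]$. Suppose that $F(t_0)<0$ for some $t_0<t_1$. Then $\xi(t_0)<0$, and $\beta_2>\frac12$ at time $t_0$. By (5.5) and the monotonicity of $\beta_2$, we have $\beta_2\ge\frac13$ on $[t_0,t_1]$. During this interval $\xi$ crosses $[0,\frac12]$, where $0\le s\le\frac45$ and hence $0\le F\le\frac{14}{15}$. There,
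$$
1-F\dot\eta\ge\sqrt{1-F^2}\,|\dot\xi|\ge\tfrac13|\dot\xi| .
$$
This gives $\mathcal D'\ge\frac16$, contradicting (5.14). The claim implies
$$
\int_0^{t_1}(1-\dot\eta)\,dt\le2\mathcal D'<1. \tag{5.15}
$$

On $[t_1,\ell_+]$ we have
$$
\frac d{dt}G(\xi)\le-\frac12g^2+\frac12(\dot\xi+g)^2 .
$$
Integrating over $[t_1,t]$, $[t,\ell_+]$ and $[t_1,\ell_+]$, and using $G(\xi_e)\ge0$, we get
$$
-0.08\le G(\xi(t))\le S+0.08+o(1),\qquad\int_{t_1}^{\ell_+}g^2dt\le3 .
$$
By (5.2), the first bound forces $-\frac12\le\xi(t)\le2$. In this range, $(\xi^2-1)^2\le25g^2$ and $1-s\le5g^2$. Hence (5.6) and (5.11) give
$$
|W_e|\le8+75+o(1)<90 .
$$
Finally, the identity $1-\dot\eta=(1-s\dot\eta+g\dot\xi)-g\dot\xi-(1-s)\dot\eta$ gives
$$
\int_{t_1}^{\ell_+}(1-\dot\eta)\,dt\le0.08+1+15+o(1)<17 .
$$
With (5.14) and (5.15), this shows that $\eta_e>Y-19$. So the endpoint lies in $O$.

**Step 5.** We construct the loop. In the $(\xi,\eta)$-plane, follow the polygonal line through
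$$
(0,0),\quad(L,Y/5),\quad(L,2Y/5),\quad(1,3Y/5),\quad(1,\eta_1).
$$
Attach a hook to it: move horizontally to $\xi=0.99$, then follow $(\dot\xi,\dot\eta)=(-g,s)$ until $\xi=0$. The shape of the hook is independent of $h$ and $\eta_1$. Let $\ell_0$ be its length and $c_0=\int s\,d\eta$ along it. Then
$$
\ell_0-c_0=0.01+G(0.99)<S+0.01 .
$$

Let $|\eta_1-Y+c_0|\le1$, and lift the curve to a trajectory from $0$. It has $|\xi|\le L$ and length $Y+O(1)$, so (5.6) and (5.7) remain valid. Before the hook, $P=0$ and $W=o(1)$. Consequently
$$
Z_e=\eta_1-Y+c_0+o(1).
$$
By the intermediate value theorem, $Z_e=0$ for some $\eta_1=Y-c_0+o(1)$. Call the resulting trajectory $\gamma_+$, and its reflection $\gamma_-$. They have the same endpoint, since $\xi_e=Z_e=0$. Their rescaled length is
$$
\eta_1+\ell_0+o(1)<Y+S+\tfrac1{40}.
$$
Their endpoint lies in $O$. Indeed, $\eta_e\ge\eta_1+c_0=Y+o(1)$. On the curved part of the hook, $P^2\le4g^2$ and $\int g^2dt\le1$, so $|W_e|\le4+o(1)$.

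Let $U_\pm$ be the sets of endpoints of competitors of sign $\pm1$. They cover $\mathcal B\cap\overline O$. They are compact, by weak compactness of controls and because the inequality $\sigma\xi\ge L/2$ at a visit to the strip passes to uniform limits. Step 4 gives $U_+\cap U_-\subset O$. Every initial arc of $\gamma_\pm$ ending in $\overline O$ is a competitor of sign $\pm1$. Lemma 2.2 completes the proof. $\Box$

## 6 Proof of the main results

### 6.1 Proof of Theorem 3.1

**Step 1.** We reduce the problem to a convex set of controls. Use the notation of Section 5.1. If $T\le\epsilon_0$ and $TJ\le2\epsilon_0$, then (C2) gives $\|v\|\le C\sqrt{\epsilon_0}$. For small $\epsilon_0$, the trajectory therefore stays in the chart and $\|p\|\le\delta/2$.

By Proposition 5.1, the set
$$
\mathcal K=\{p;\ \|p\|\le\delta,\ I(p)\le Tc\}
$$
is convex and weakly compact, and it lies in $\{\|p\|\le\delta/2\}$. The functional $I$ is weakly lower semicontinuous and $\zeta$ is weakly continuous. Hence Problem II has a solution for each target in $\mathcal R(T,c)$, and
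$$
\mathcal R(T,c)=(\pi,\zeta)(\mathcal K).
$$
In particular, this set and all lower sublevel sets of $V$ are compact.

Put $D=\pi(\mathcal K)$ and $\mathcal K_x=\mathcal K\cap\pi^{-1}(x)$. The set $D$ is compact and convex. For $x\in D$, the set $\zeta(\mathcal K_x)$ is a compact interval $[z_-(x),z_+(x)]$. This gives (3.1).

**Step 2.** We describe $D$. Let $p_x$ be the unique minimizer of $I$ on $\mathcal K_x$, and put $I_*(x)=I(p_x)$ and $z_0(x)=\zeta(p_x)$. The control $p_x$ also minimizes $I$ on $\{\|p\|\le\delta,\ \pi p=x\}$.

Adding the constant function $x'-x$ moves a control from the fiber over $x$ to the fiber over $x'$. For nearby $x,x'\in D$, Proposition 5.1 therefore gives
$$
|I_*(x')-I_*(x)|\le C|x'-x|,\qquad\|p_x+(x'-x)-p_{x'}\|^2\le C|x'-x| .
$$
So $I_*$ and $z_0$ are continuous. The function $I_*$ is also strictly convex.

The same translation shows that $\{I_*<Tc\}\subset\operatorname{int}D$, and strict convexity gives the reverse inclusion. The minimum of $I_*$ is $TV_*$, attained at an interior point $x_*$. Along each ray from $x_*$, the function $I_*$ increases strictly to $Tc$. Hence
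$$
\chi(x)=\sqrt{I_*(x)-TV_*}\ \frac{x-x_*}{|x-x_*|},\qquad\chi(x_*)=0,
$$
is a homeomorphism of $D$ onto the closed $(n-1)$-ball of radius $\sqrt{T(c-V_*)}$.

**Step 3.** We establish the regularity of $z_\pm$. Let $x\in\operatorname{int}D$, let $p\in\mathcal K_x$, and let $C$ be a Lipschitz constant of $I$. For $x'$ close to $x$, put
$$
p'=(1-\tau)p+\tau p_x+(x'-x),\qquad\tau=\frac{C|x'-x|}{Tc-I_*(x)} .
$$
Convexity gives $p'\in\mathcal K_{x'}$. Moreover $|\zeta(p')-\zeta(p)|=O(|x'-x|)$, locally uniformly in $x$. Thus $z_\pm$ are locally Lipschitz in $\operatorname{int}D$.

Since $\mathcal R(T,c)$ is compact, $z_+$ is upper semicontinuous and $z_-$ is lower semicontinuous on $D$. For $x\in\partial D$ we have $\mathcal K_x=\{p_x\}$, so $z_-(x)=z_+(x)$. Both functions are therefore continuous at boundary points too.

**Step 4.** We show that $z_-<z_+$ in $\operatorname{int}D$. Otherwise, for some $x$, the function $\zeta$ is constant on the nonempty set
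$$
\mathcal N=\{p\in\mathcal K_x;\ I(p)<Tc\},
$$
which is open in $\pi^{-1}(x)$. Every $p\in\mathcal N$ is then abnormal. Since $\Delta_{y_0}$ is a hyperplane, we can normalize the abnormal covectors $\psi_p(\cdot)$ to have the same nonzero initial value. Then $\psi_p(t)$ depends only on $p|_{[0,t]}$.

Let $\mathcal G$ be the set of vector fields annihilated by $\psi_p(t)$ for all $p\in\mathcal N$ and all $t\in[0,\frac12)$. It contains the frame $e_i=\partial_{x_i}+\omega_i\partial_z$ of $\Delta$.

Take $X\in\mathcal G$, $p\in\mathcal N$, $t<\frac12$ and $a\in\mathbb R^m$. Replace $p$ by $a$ on a short interval $[t,t+\tau]$, and add a constant on $[\frac12,1]$ to restore $\pi p=x$. For small $\tau$, the new control belongs to $\mathcal N$. By (2.1), the right derivative of $\langle\psi,X\rangle$ at $t$ is an affine function of $a$ with linear part
$$
\sum_i a_i\langle\psi_p(t),[e_i,X]\rangle .
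$$
This derivative vanishes for every $a$, so $[e_i,X]\in\mathcal G$. Thus $\psi_p(0)$ annihilates all iterated brackets, contradicting (C1).

Now map $D$ onto a round disc by $\chi$, and map each interval $[z_-(x),z_+(x)]$ affinely onto the corresponding vertical chord of the round ball. The result is a continuous bijection between compact sets. This proves (i).

**Step 5.** We prove (ii). If $f_0=0$, upper semicontinuity of $V$ follows from the openness of $E$ and the continuity of $J$. Lower semicontinuity follows from Step 1. So, under the hypothesis of (ii), $V$ is continuous at every point of $\mathcal R(T,c)$.

By Lemma 2.1, $TV(x,\cdot)$ is strictly decreasing on $[z_-(x),z_0(x)]$ and strictly increasing on $[z_0(x),z_+(x)]$, with minimum $I_*(x)$. Its value at $z_\pm(x)$ is $Tc$, since a smaller value would allow the interval to be extended. Define
$$
H(x,z)=T^{-1/2}\Big(\chi(x),\ \operatorname{sgn}\big(z-z_0(x)\big)\sqrt{TV(x,z)-I_*(x)}\Big).
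$$
This map is continuous, because the square root vanishes where the sign changes. It maps each vertical fiber of $\mathcal R(T,c)$ bijectively onto the corresponding chord of the closed ball of radius $\sqrt{c-V_*}$. Hence it is a homeomorphism onto that ball, and $|H|^2=V-V_*$. $\Box$

### 6.2 Proof of Theorem 3.2

Put $\Pi(\epsilon,q)=(\epsilon,d_\epsilon(q))$. We first show that $\Pi$ is a topological submersion near each point $(0,q_0)$ with $d_0(q_0)=1$.

We use the following compactness property. If $(\epsilon_j,q_j)\to(0,q_0)$, any corresponding sequence of minimizers has a subsequence converging strongly in $L^2$ to a minimizer for $(0,q_0)$. Indeed, a weak limit reaches $q_0$, and the norms converge to $d_0(q_0)$.

**Case I. All minimizers for $(0,q_0)$ are regular.** By (2.2), their multipliers satisfy $\psi_1(\Xi)=1$. By the compactness property, all minimizers for nearby $(\epsilon,q)$ are regular and satisfy $\psi_1(\Xi)>\frac12$. The implicit function theorem then gives
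$$
\tfrac12d_\epsilon(\delta_{e^{-\tau}}q)^2\le\tfrac12d_\epsilon(q)^2-\tfrac\tau2+o(\tau)\qquad(\tau\downarrow0).
$$
On a closed segment of a dilation orbit in this neighborhood, the continuous function $d_\epsilon$ can therefore attain its minimum only at the initial point. So $d_\epsilon$ is strictly increasing along these orbits.

In coordinates $(x,z)$ with $\Xi=\partial_z$, the map $(\epsilon,x,z)\mapsto(\epsilon,x,d_\epsilon(x,z))$ is continuous and injective. By invariance of domain it is a chart, and in this chart $\Pi$ is a projection.

**Case II. The point $q_0$ is reached by an abnormal minimizer $u_0$.** Let $\psi_1$ be as in (C3). The hyperplanes $\ker\psi_1$ and $\operatorname{Im}D_{u_0}E_0$ are different, because $\psi_1(D_{u_0}E_0(u_0))=1$. Choose affine coordinates $(x,z)$ centered at $q_0$ such that
$$
\psi_1(\partial_z)=0,\qquad\partial_z\notin\operatorname{Im}D_{u_0}E_0 .
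$$
Then $x\circ E_0$ is a submersion at $u_0$, with kernel $\mathcal N=\ker D_{u_0}E_0$. The implicit function theorem parametrizes the controls near $u_0$ smoothly as $U(\epsilon,x,k)$, with $k$ in a small ball of $\mathcal N$, so that
$$
x\big(E_\epsilon(U(\epsilon,x,k))\big)=x,\qquad U(0,0,0)=u_0,\qquad\partial_kU(0,0,0)=\mathrm{Id}.
$$

Put $I=\frac12\|U\|^2$ and $\zeta=z\circ E_\epsilon\circ U$. Differentiate the constraint, and use the fact that $\psi_1$ involves only $dx$. At the origin this gives
$$
\partial_xI=\psi_1,\qquad\partial_kI=0,\qquad\partial_k^2I(k,k)=\|k\|^2-\psi_1\big(D^2_{u_0}E_0(k,k)\big).
$$
By (3.3), after shrinking the neighborhoods, $I(\epsilon,x,\cdot)$ is strictly convex on a fixed ball. It has an interior minimum point depending smoothly on $(\epsilon,x)$. Let $I_*(\epsilon,x)$ and $z_0(\epsilon,x)$ be the values of $I$ and $\zeta$ there. Then $\partial_xI_*\ne0$ near the origin.

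Since $u_0$ is the only minimizer for $(0,q_0)$, the compactness property places every minimizer for nearby $(\epsilon,q)$ in this parametrization. By Lemma 2.1,
$$
\varsigma=\operatorname{sgn}(z-z_0)\sqrt{\tfrac12d_\epsilon(x,z)^2-I_*(\epsilon,x)}
$$
is continuous and strictly increasing in $z$. By invariance of domain, $(\epsilon,x,\varsigma)$ is a continuous chart. In it,
$$
\tfrac12d_\epsilon^2=I_*(\epsilon,x)+\varsigma^2,
$$
so $\Pi$ becomes a smooth submersion.

**Conclusion.** The map $\Pi$ is proper over a neighborhood of $(0,1)$. By the two cases, it is a topological submersion over a smaller rectangle around that point. By Siebenmann's theorem, it is a fiber bundle there, with fiber $\{d_0=1\}\cong S^{n-1}$.

Fixing a small $\epsilon>0$, we see that $d(y_0,\cdot)$ is a locally trivial $S^{n-1}$-bundle near the level $\epsilon$. Thus, for some $r_1>0$,
$$
d(y_0,\cdot):B(y_0,r_1)\setminus\{y_0\}\to(0,r_1)
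$$
is a fiber bundle over an interval, and hence is trivial. Let $\nu$ be the $S^{n-1}$-component of a trivialization. Then $H(y)=d(y_0,y)\nu(y)$, with $H(y_0)=0$, has the required properties for any $r_0<r_1$. $\Box$

### 6.3 Proof of Theorem 3.3

**Step 1.** We treat $(m,n)=(2,4)$. Let $\rho_k=10^{-k}$, and put
$$
A^{(k)}=\rho_k^NA_{h_k}\Big(\frac{x_1}{\rho_k},\frac{x_2}{\rho_k}\Big),\qquad
B^{(k)}=\rho_k^{N+1}B_{h_k}\Big(\frac{x_1}{\rho_k},\frac{x_2}{\rho_k},\frac{x_3}{\rho_k^{N+1}}\Big).
$$
These terms are supported in $\{\rho_k/5<x_2<2\rho_k\}$. Consider the orthonormal frame
$$
f_1=\partial_{x_1},\qquad f_2=\partial_{x_2}+\Big(x_1^N+\sum_{k\ge1}A^{(k)}\Big)\partial_{x_3}+\Big(x_1^{N+1}+\sum_{k\ge1}B^{(k)}\Big)\partial_{x_4}. \tag{6.1}
$$
By the $i$th rescaling we mean passing to the coordinates
$$
(x_1/\rho_i,\ x_2/\rho_i,\ x_3/\rho_i^{N+1},\ x_4/\rho_i^{N+2})
$$
and dividing lengths by $\rho_i$. It turns (6.1) into (5.4) with $h=h_i$, where $A'$ and $B'$ collect the terms with $k\ne i$.

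The coefficients of $A_h$ and $B_h$ tend to zero in $C^\infty$. We can therefore choose the numbers $h_k$ successively so that:

- Proposition 5.2 applies with $h=h_k$;
- the coefficients of $A^{(k)}$ and $B^{(k)}$ have $C^k$ norm at most $2^{-k}$;
- for each $i<k$, the contribution of these terms to the left side of (5.3) in the $i$th rescaling is at most $2^{-k}h_i^{\kappa+2}$.

The frame (6.1) is then smooth. Its two series have degree less than $N$ in $x_1$. Hence $(\operatorname{ad}f_1)^Nf_2$ and $(\operatorname{ad}f_1)^{N+1}f_2$ span the $(x_3,x_4)$-plane at every point, and the frame is bracket generating.

In the $i$th rescaling, the terms with $k<i$ vanish on $\{x_2<2\}$, so (5.3) holds. Put $r_i=\rho_i\big(1+h_i(S+\frac1{40})\big)$. Proposition 5.2 gives a loop in $B(0,r_i)$ whose class in $H_1(\overline B(0,r_i);\mathbb Z)$ has infinite order. Both balls thus have nonzero first homology.

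**Step 2.** For general $m\ge2$ and $n\ge m+2$, add coordinates $z_1,\dots,z_{n-m-2}$, and add $\sum_jx_1^{N+2j}\partial_{z_j}$ to $f_2$. Then take the product with Euclidean $\mathbb R^{m-2}$. Repeated brackets with $f_1$ again show that the structure is bracket generating.

The new coefficients are even in $x_1$, so the two halves of each loop lift to trajectories of the same length with a common endpoint. The projection to $\mathbb R^4$ does not increase distances, and it sends the lifted loop to the original one. The lifted loop is therefore homologically nontrivial in both the open and the closed ball of radius $r_i$. $\Box$

Corollary 3.2 follows from Corollary 3.1, Theorem 3.3 and the Riemannian case.

## References

[1] A. A. Agrachev, *Tangent hyperplanes to subriemannian balls*, arXiv:1504.00497.

[2] A. Agrachev, D. Barilari and U. Boscain, *A Comprehensive Introduction to Sub-Riemannian Geometry*, Cambridge University Press, 2020.

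[3] A. Agrachev, B. Bonnard, M. Chyba and I. Kupka, *Sub-Riemannian sphere in Martinet flat case*, ESAIM Control Optim. Calc. Var. 2 (1997).

[4] A. Agrachev and P. W. Y. Lee, *Continuity of optimal control costs and its application to weak KAM theory*, Calc. Var. Partial Differential Equations 39 (2010).

[5] A. A. Agrachev and Yu. L. Sachkov, *Control Theory from the Geometric Viewpoint*, Springer, 2004.

[6] Yu. Baryshnikov, *On small Carnot–Carathéodory spheres*, Geom. Funct. Anal. 10 (2000).

[7] A. Bellaïche, *The tangent space in sub-Riemannian geometry*, in Sub-Riemannian Geometry, Progr. Math. 144, Birkhäuser, 1996.

[8] A. Bravo-Doddoli and R. Montgomery, *Geodesics in jet space*, Regul. Chaotic Dyn. 27 (2022).

[9] Y. Chitour, F. Jean, R. Monti, L. Rifford, L. Sacchelli, M. Sigalotti and A. Socionovo, *Not all sub-Riemannian minimizing geodesics are smooth*, arXiv:2501.18920.

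[10] Q. Cui, L. Deng and X. Zhang, *Second order optimality conditions for optimal control problems on Riemannian manifolds*, arXiv:1508.06175.

[11] A. Lerario, L. Rizzi and D. Tiberio, *A sub-Riemannian endpoint map with no regular values*, arXiv:2609.05991.

[12] W. Liu and H. J. Sussmann, *Shortest paths for sub-Riemannian metrics on rank-two distributions*, Mem. Amer. Math. Soc. 118 (1995).

[13] R. Montgomery, *A Tour of Subriemannian Geometries, Their Geodesics and Applications*, American Mathematical Society, 2002.

[14] B. T. Polyak, *Convexity of nonlinear image of a small ball with applications to optimization*, Set-Valued Anal. 9 (2001).

[15] L. Rifford, *Sub-Riemannian Geometry and Optimal Transport*, Springer, 2014.

[16] L. Rizzi and G. Rovelli, *Topology and regularity of small sub-Riemannian balls under an index condition*, arXiv:2610.38962.

[17] L. C. Siebenmann, *Deformation of homeomorphisms on stratified sets*, Comment. Math. Helv. 47 (1972).
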